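\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{prev}[thm]{Previous results}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\n}{\mathfrak n}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title[\'Etale endomorphisms and Abelian fibrations]
{\'Etale endomorphisms and Abelian fibrations\\ in positive characteristic}
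\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an \'etale endomorphism of degree $>1$ of a smooth, projective
variety $X$ in characteristic $p>0$. We prove that $X$ is fibered by \'etale
quotients of Abelian varieties, and that $f$ induces an automorphism of the
base. This settles the positive characteristic form of a conjecture of Fujimoto
and Nakayama, in every dimension and for every $p$.

The main tool is a theorem that produces differential forms on \'etale covers
from local systems with large monodromy.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective variety over an algebraically closed field $k$,
and $f:X\to X$ an \'etale morphism of degree $d>1$.

The basic examples are isogenies of Abelian varieties and of Abelian schemes.
Fujimoto and Nakayama conjectured that, for $k=\mathbb C$ and $\kappa(X)\geq 0$,
a finite \'etale cover of $X$ is always an Abelian scheme. They proved this for
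3-folds \cite{Fuj02, FN07}, using minimal models, abundance and the
Beauville--Bogomolov decomposition.

In characteristic $p$ these tools are not available in general, and the
statement has to allow multiple fibers; see (\ref{rems}.1). With this
correction, we prove it in all dimensions, with no assumption on the Kodaira
dimension.

\begin{thm}\label{main}
Let $X$ be a smooth, projective variety over an algebraically closed field of
characteristic $p>0$, and $f:X\to X$ an \'etale morphism of degree $d>1$. Then
there are a morphism $h:X\to T$ onto a normal, projective variety, with
$h_*\OO_X=\OO_T$, and an automorphism $\sigma$ of $T$, such that
$h\circ f=\sigma\circ h$ and the following hold.
\begin{enumerate}
\item The reduced fiber through $x\in X(k)$ is the closure of
$\bigcup_n f^{-n}\bigl(f^n(x)\bigr)$.
\item Every reduced fiber has a finite \'etale cover by an Abelian variety of
dimension $\dim X-\dim T>0$. The general fiber is smooth.
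\end{enumerate}
After replacing $X$ by a finite \'etale Galois cover to which $f$ lifts, we also
have the following.
\begin{enumerate}\setcounter{enumi}{2}
\item Every reduced fiber is an Abelian variety.
\item There are an open $T^\circ\subset T$, whose complement has codimension
$\geq 2$, and an Abelian scheme over $T^\circ$ that acts on $h^{-1}(T^\circ)$.
The action is transitive on the geometric points of each fiber, and the generic
fiber is a torsor.
\end{enumerate}
\end{thm}

\begin{cor}\label{psef}
If $K_X$ is pseudo-effective, then the conclusions of Theorem~\ref{main} hold
for every surjective, separable endomorphism of degree $>1$.
\end{cor}

Indeed, if $D$ is the ramification divisor, then
$K_X\sim (f^n)^*K_X+\sum_{i<n}(f^i)^*D$. Taking degrees with respect to an ample
divisor and letting $n\to\infty$ shows that $D=0$.

\begin{prev}
Over $\mathbb C$, Nakayama and Zhang \cite{NZ09} reduce the study of \'etale
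endomorphisms to special classes of varieties, assuming the minimal model and
abundance conjectures. Van Limbeek \cite{vL18} studies self-covers of compact
manifolds all of whose iterates are Galois.

In characteristic $p$, separable endomorphisms of surfaces are treated in
\cite{Nak10}, and polarized endomorphisms of 3-folds in \cite{CMZ20}. We do not
know of an earlier structure theorem for arbitrary \'etale endomorphisms, even in
dimension 3.
\end{prev}

\begin{rems}\label{rems}{\ }

(\ref{rems}.1) Let $E$ be an ordinary elliptic curve, and let $\mu_p\subset E$
act on $\PP^1$ by scaling. Then $[1+p]\times 1$ descends to an \'etale
endomorphism of $X:=(E\times\PP^1)/\mu_p$, and $h:X\to\PP^1/\mu_p$ has 2 fibers
of multiplicity $p$. Every connected, finite \'etale cover of $X$ has the same
form. Thus one cannot make $h$ smooth by an \'etale cover.

(\ref{rems}.2) The degree of $f$ may be divisible by $p$. We do not know whether
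one can take $T^\circ=T$ in (\ref{main}.4). The proof uses characteristic $p$ in
an essential way, and we make no claim over $\mathbb C$.
\end{rems}

\section{The main technical theorem}

From now on, all varieties are in characteristic $p>0$. The letter $\ell$
denotes any prime; $\ell=p$ is allowed.

Let $Z$ be a variety over an algebraically closed field. A continuous
representation $\rho:\pi_1(Z)\to \mathrm{GL}_r(\Q_\ell)$ is called
{\it arithmetic} if it extends to $\pi_1(\mathcal Z)$ for some model
$\mathcal Z\to S$ of $Z$, where $S$ is integral and of finite type over $\F_p$.

\begin{thm}\label{forms}
Let $Z$ be a normal, projective variety over an algebraically closed field of
characteristic $p$. Assume that there is a constant $C$ such that
$$
h^0\bigl((Z')^{\rm sm},\Omega^i\bigr)\leq C
$$
for every $i$ and every connected, finite \'etale cover $Z'\to Z$. Then every
arithmetic representation of $\pi_1(Z)$ is unipotent on an open subgroup.
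\end{thm}

Theorem~\ref{main} is derived from this as follows. The iterates of $f$
determine a normal subgroup $N\subset\pi_1(X)$, and the conjugation action on
$N$ gives arithmetic representations (Section~\ref{pi.sec}).
Theorem~\ref{forms}, proved in Section~\ref{forms.sec}, applies to the closure
of $\bigcup_n f^{-n}(f^n(\eta))$, where $\eta$ is the generic point. We get a
divisible torsion group acting on a cover of this closure, and show that the
cover is an Abelian variety (Section~\ref{gen.sec}). The same torsion group then
rules out degenerations and points of indeterminacy (Section~\ref{fib.sec}).

\section{Fundamental groups}\label{pi.sec}

\begin{say}[Classes]\label{classes}
Write $x\sim y$ if $f^n(x)=f^n(y)$ for some $n$. Let $[x]$ denote the class of
$x$, and $Z_x$ its closure. Set
$$
R_n:=\{(x,y): f^n(x)=f^n(y)\}\subset X\times X.
$$
Both projections $R_n\to X$ are finite \'etale, and $R_n$ is open and closed in
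$R_{n+1}$. Since $f$ is open and closed, $Z_x$ is a union of classes. Since $f$
is \'etale, so is the singular locus of $Z_x$.

Pull-back by $f$ is injective, hence bijective, on $N^1(X)_\Q$. Thus, for every
$n$, every divisor is numerically the pull-back of a $\Q$-divisor by $f^n$.
\end{say}

\begin{say}[The contraction group]\label{contr}
Let $\tilde X\to X$ be the universal pro-\'etale cover, with deck group $G$.
Then $f$ lifts to an automorphism $\tilde f$ of $\tilde X$, and
$\phi(g):=\tilde f g\tilde f^{-1}$ maps $G$ isomorphically onto an open subgroup
of index $d$. Set
$$
N:=\{g\in G:\phi^n(g)\to 1\}\quad\mbox{and}\quad Q:=\textstyle\bigcap_n\phi^n(G).
$$
Then $G=N\rtimes Q$ and $\phi(Q)=Q$ by \cite{Rei14}. We recall the argument. The
group $G$ is topologically finitely generated \cite[X.2.9]{SGA1}, so the
intersection $G_m$ of all open subgroups of index $\leq m$ is open. It satisfies
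$\phi(G_m)\subset G_m$. The finite group $G/G_m$ is the semidirect product of
the kernel and the image of $\phi^n$ for $n\gg 0$, and we pass to the limit.

Put $\hat N:=\bigcup_n\tilde f^{-n}N\tilde f^{n}\subset\Aut(\tilde X)$. This is a
locally compact group with $N$ as an open subgroup, and $\phi$ is a contracting
automorphism of it. The following are immediate.
\begin{enumerate}
\item $N$ acts simply transitively on $\varprojlim G/\phi^n(G)$, the fiber of
the tower of covers $f^n:X\to X$.
\item The group $\hat N\rtimes Q=\bigcup_n\tilde f^{-n}G\tilde f^{n}$ acts freely
on $\tilde X$. The classes are the images in $X$ of the $\hat N$-orbits.
\item $\tilde f$ descends to an \'etale endomorphism of $X_m:=\tilde X/G_m$. Its
contraction group is $N\cap G_m$, and $\hat N$ is unchanged. So every class of
$X_m$ maps onto a class of $X$.
\end{enumerate}
This paragraph applies to any finite \'etale self-map of the scheme underlying a
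normal, projective variety. The map need not be linear over the base field.
\end{say}

\begin{prop}\label{lie}
$\hat N=\prod_{\ell\mid d}\exp(\n_\ell)$, where $\n_\ell$ is a finite
dimensional, nilpotent Lie algebra over $\Q_\ell$.
\end{prop}

Proof. A totally disconnected, locally compact group with a contracting
automorphism is the product of a torsion group and of finitely many $\ell$-adic
Lie groups, all stable under the automorphism \cite[Thm.B]{GW10}. The Lie
factors are unipotent \cite[3.5]{Wan84}, and a nontrivial one contributes a
positive power of $\ell$ to $[N:\phi(N)]=d$. So we need to show that $N$ is
torsion free. (Finiteness of cohomology is used in a related way in \cite{QSW}.)

Fix $\ell$, and take \'etale cohomology with $\F_\ell$ coefficients. A class
$c\in H^b(\tilde X)$ comes from one of the finite groups $H^b(X_m)$, and
$\tilde f^*$ is bijective on $H^b(\tilde X)$. So $(\tilde f^a)^*c=c$ for some
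$a>0$. The stabilizer of $c$ in $G$ is open, hence for $g\in N$ and $j\gg 0$ we
have
$$
g^*c=g^*(\tilde f^{aj})^*c=(\tilde f^{aj})^*\phi^{aj}(g)^*c=c.
$$
The Hochschild--Serre spectral sequence therefore has the form
$$
E_2^{a,b}=H^a(N)\otimes H^b(\tilde X)\Rightarrow H^{a+b}(\tilde X/N).
$$
It has an endomorphism induced by $\tilde f$. Every element of $E_2^{0,b}$ is
periodic under it. For $a>0$, every element of $E_2^{a,b}$ is killed by a power
of it, since $\phi$ contracts $N$. So all differentials vanish on $E^{0,*}$, and
then everywhere, by $H^*(N)$-linearity. Thus $H^*(N)$ injects into
$H^*(\tilde X/N)$, which is 0 in degrees $>2\dim X$.

Assume that $\tau\in N$ has order $\ell$. Take a finite quotient of $N$ in which
$\tau$ survives. The total Chern class of its regular representation restricts
to $(1-u^{\ell-1})^r$ in $H^*(\langle\tau\rangle)$, where $r>0$ and $u$ is a
generator of $H^2$. So $H^{>0}(N)$ contains a homogeneous element that is not
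nilpotent, a contradiction. \qed

\begin{lem}\label{arith}
The conjugation representation of $G$ on $\n_\ell$ is arithmetic.
\end{lem}

Proof. Choose a smooth model $\mathcal X\to S$, with $S$ normal, on which $f$ is
finite \'etale. Let $\Pi\supset G$ be the fundamental group of its generic
fiber. The $G_m$ are normal in $\Pi$ and $\phi$ extends to $\Pi$, so $N$ is
normal in $\Pi$. An element of the kernel of the surjection
$\Pi\to\pi_1(\mathcal X)$ acts trivially on the fiber of the tower $f^n$. Since
$N$ acts faithfully on this fiber, the element centralizes $N$. \qed

\section{Differential forms on \'etale covers}\label{forms.sec}

Here we prove Theorem~\ref{forms}. A bound on differential forms gives a bound
on the part of crystalline cohomology that has small slopes. As in \cite{Esn03},
this forces the existence of rational points. We apply this to all twists of all
covers at once.

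\begin{say}[A correspondence]\label{corr}
Let $\pi:Y\to Z$ be an alteration with $Y$ smooth and projective \cite{dJ96}.
Set $U:=Z^{\rm sm}$ and $Y_U:=\pi^{-1}(U)$. Represent the refined pull-back of
the diagonal of $U$ by a cycle on $Y_U\times_UY_U$, and take its closure. After
altering the components, we can write a positive multiple of the closure as
$$
E=\textstyle\sum_a n_a\,[Y_a\to Y\times_ZY],
$$
where $n_a\in\Z$ and the $Y_a$ are smooth and projective, of dimension $\dim Z$.

For a connected, finite \'etale cover $Z'\to Z$, base change gives $U'$, $Y'$,
$Y'_U$ and $Y'_a$. Let $H^i(Y')$ denote rational crystalline cohomology. Then $E$
acts on it as $\sum n_a\,p_{2*}p_1^*$, preserving the image of integral
cohomology. This action commutes with Frobenius, with deck transformations and
with pull-back to further covers.

Up to a fixed positive factor,
$$
(Ex)|_{Y'_U}=\pi^*\pi_*\bigl(x|_{Y'_U}\bigr).
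\eqno{(\ref{corr}.1)}
$$
Indeed, this is the formula for composing correspondences in rigid cohomology
\cite{CD12}, which maps functorially to rational crystalline cohomology.

Let $P^i(Z')\subset H^i(Y')$ be the largest summand on which $E$ is invertible.
It is an $F$-isocrystal. By (\ref{corr}.1), $P^0(Z')$ consists of the constants.
\end{say}

The next estimate is a variant of Nygaard's proof that the Newton polygon lies
above the Hodge polygon \cite{Nyg81}.

\begin{lem}\label{slopes}
Let $i\geq 1$, and let $s$ run through the slopes of $P^i(Z')$, counted with
multiplicity. Then
$$
\textstyle\sum_s\max\{s-i+1,0\}\leq h^0(U',\Omega^i).
$$
\end{lem}

Proof. On a smooth variety, let $\mathcal N^j\subset W\Omega^\bullet$ be the
Nygaard filtration of the de Rham--Witt complex, $\varphi$ the Frobenius, and
$\varphi_j:=p^{-j}\varphi:\mathcal N^j\to W\Omega^\bullet$. Then
$p^jW\Omega^\bullet\subset\mathcal N^j$, the map $\varphi_j$ is bijective for $j$
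larger than the dimension, and the cone of $p:\mathcal N^{j-1}\to\mathcal N^j$ is
functorially quasi-isomorphic to $\Omega^{\geq j}$; see \cite{Nyg81} or
\cite[Sec.8.1]{BMS19}. So the cone of $\varphi_{i-1}$ is an iterated extension
of the $\Omega^{\geq j}$ for $j\geq i$.

For any of these complexes $\mathcal K$, let $\mathsf C(\mathcal K)$ be the
homotopy fiber of
$$
R\Gamma(U',\mathcal K)\oplus R\Gamma(Y',\mathcal K)\to R\Gamma(Y'_U,\mathcal K).
$$
The group $H^i\mathsf C(\Omega^{\geq j})$ is 0 for $j>i$. For $j=i$ it consists
of pairs of closed $i$-forms that agree on the dense open set $Y'_U$, so it
injects into $H^0(U',\Omega^i)$. Thus the cokernel of
$$
\varphi_{i-1}:H^i\mathsf C(\mathcal N^{i-1})\to H^i\mathsf C(W\Omega^\bullet)
$$
has length $\leq h^0(U',\Omega^i)$.

Let $L\subset M$ be the images of these 2 groups under the natural maps to
$H^i(Y')$. They are lattices in the same sub-isocrystal $M_\Q$, which contains
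$P^i(Z')$ by (\ref{corr}.1). The colength of $p^{1-i}\varphi(L)$ in $M$ is at
most $h^0(U',\Omega^i)$. The same then holds for the images $\bar L\subset\bar M$
in the quotient of $M_\Q$ with slopes $>i-1$. There the colength equals
$\operatorname{length}(\bar M/\bar L)+\sum(s-i+1)$, summing over the slopes of
this quotient. \qed

\begin{say}[Reduction to a finite field]\label{red}
Assume the hypothesis of Theorem~\ref{forms}, and let $\rho$ be arithmetic.
Spread out $Z,Y,Y_a$ and $\rho$ over a smooth $\F_p$-variety $S$. We may assume
that $\mathcal Z\to S$ is flat and projective with geometrically integral
fibers, and that the models of $Y$ and $Y_a$ are smooth and projective over $S$.
Let $Z_0$ be the fiber over a point of $S(\bar\F_p)$. By \cite[X.1.4]{SGA1},
$\pi_1(Z)$ and $\pi_1(Z_0)$ have the same image under $\rho$.

Let $Z_0'\to Z_0$ be a connected, finite \'etale cover. It extends over an
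\'etale neighborhood of our point of $S$, with geometrically connected fibers.
The spaces $P^i$ of these fibers form a convergent $F$-isocrystal \cite{Ogu84}.
Newton polygons go up under specialization \cite{Cre86}, and
$s\mapsto\max\{s-i+1,0\}$ is convex. So, for $i\geq 1$, (\ref{slopes}) shows that
$P^i(Z'_0)$ has at most $2C$ slopes that are $\geq i-\frac12$.

Choose a field of definition $\F_q$ for $Z'_0$. By \cite{KM74}, the projector
onto $P^i$ is a polynomial in $E$ with rational coefficients, and the
characteristic polynomial of the $q$-Frobenius on $P^i$ is rational. Its roots
have absolute value $q^{i/2}$ \cite{Del74, KM74}, so they are permuted by
$\alpha\mapsto q^i/\alpha$. Hence $P^i(Z'_0)$ has at most $2C$ slopes that are
$\leq\frac12$.

Let $P^*_{\rm low}(Z'_0)$ be the part of $\bigoplus_iP^i(Z'_0)$ with slopes
$\leq\frac12$. Its dimension is bounded independently of $Z'_0$, and pull-back to
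further covers is injective. We say that $Z'_0$ is {\it stable} if this dimension
is maximal. Every connected, finite \'etale cover of a stable cover is stable.
\end{say}

\begin{lem}\label{conj}
Let $Z'_0$ be stable. Assume that it is defined over $\F_q$, together with the
data of (\ref{corr}), and has an $\F_q$-point. Then there is an $m>0$ such that
the elements of degree $m$ in its arithmetic fundamental group form finitely
many orbits under conjugation by $\pi_1(Z'_0)$.
\end{lem}

Proof. Let $\Fr$ be the $q$-Frobenius, and write
$$
c(m):=\textstyle\sum_i(-1)^i\operatorname{tr}\bigl(E\circ\Fr^m,\,
P^i_{\rm low}(Z'_0)\bigr)=\sum_\alpha a_\alpha\alpha^m,
$$
where the $\alpha$ are the distinct eigenvalues of $\Fr$. The eigenvalue 1 occurs
only in degree 0, so $a_1\neq 0$. By a Vandermonde argument, $c(m)$ does not tend
to 0 $p$-adically. Fix $m$ such that $|c(m)|_p>|q|_p^{m/2}$.

Let $Z''_0\to Z'_0$ be the cover given by an open, characteristic subgroup of
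$\pi_1(Z_0')$. The rational point gives it an $\F_q$-structure. Let $\delta$ be
a deck transformation. We compute the Lefschetz number of
$E\circ\delta\circ\Fr^m$ on $Y''_0$.

By stability, $P^*_{\rm low}(Z''_0)=P^*_{\rm low}(Z'_0)$. So $\delta$ acts
trivially on this part, which contributes $c(m)$. On the rest of $P^*$, the
eigenvalues of $\delta\circ\Fr^m$ have absolute value $<|q|_p^{m/2}$, since some
power of $\delta\circ\Fr^m$ is a power of $\Fr$. The operator $E$ commutes with
$\delta\circ\Fr^m$, has integral eigenvalues, and is nilpotent on the complement
of $P^*$. So the Lefschetz number is not 0.

Thus some $Y''_{a,0}$ has a point whose 2 images in $Y''_0$ differ by
$\delta\circ\Fr^m$. These images lie over the same point $z\in Z''_0$, so
$\delta(\Fr^m(z))=z$. The image of $z$ in $Z'_0$ is an $\F_{q^m}$-point, and it
determines $\delta\circ\Fr^m$ up to conjugation by a deck transformation. So the
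elements $\delta\circ\Fr^m$ form at most $\#Z'_0(\F_{q^m})$ conjugacy classes.
This bound is independent of $Z''_0$, and we pass to the limit. \qed

\begin{say}[Proof of Theorem~\ref{forms}]
Restrict $\rho$ to the arithmetic fundamental group of $Z_0$ and semisimplify.
Choose a stable $Z'_0$ and $\F_q$ as in (\ref{conj}), such that the Zariski
closure $\mathbb G$ of the arithmetic image is connected. It is reductive. Let
$\Delta$ be the image of $\pi_1(Z'_0)$. We need to show that $\Delta$ is finite.

By (\ref{conj}), some coset $\Delta g\subset\mathbb G(\Q_\ell)$ is a finite union
of $\Delta$-conjugacy classes. These are compact, hence open in $\Delta g$. So
$\operatorname{Ad}(g)$ has no nonzero fixed vector in $\Lie\Delta$.

However, $\Lie\Delta$ is an ideal of $\Lie\mathbb G$. An element of a connected,
reductive group acts trivially on the center of the Lie algebra, and has a
nonzero fixed vector in each simple ideal. Thus $\Lie\Delta=0$. \qed
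\end{say}

\section{The class of the generic point}\label{gen.sec}

\begin{say}[Making the generic point fixed]\label{setup}
Let $\mathbb K$ be an algebraic closure of $k(X)$, and $\eta\in X(\mathbb K)$ the
generic point. Extend $f^*:k(X)\to k(X)$ to an automorphism $\tau$ of
$\mathbb K$. Then $F:=f\times\Spec\tau$ is a finite \'etale, $\tau$-linear
self-map of $X_{\mathbb K}$. It fixes $\eta$ and has the same classes as $f$. In
particular, $[\eta]=\bigcup_nF^{-n}(\eta)$ and $F^{-1}(Z_\eta)=Z_\eta$.

Therefore $F^{-1}$ permutes the irreducible components of $Z_\eta$, and each of
them is a union of classes. So $Z_\eta$ is irreducible. It is smooth at $\eta$ by
(\ref{classes}). Let $Z$ be its normalization. Then $F$ lifts to a finite \'etale
self-map of $Z$ of degree $d$, and (\ref{contr}) applies to it.

The map $\pi_1(Z)\to\pi_1(X_{\mathbb K})=G$ sends the contraction group of $Z$ to
$N$. Both act simply transitively on $\varprojlim F^{-n}(\eta)$, so this is an
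isomorphism. We identify the 2 groups.
\end{say}

\begin{lem}\label{unip}
An open subgroup of $\pi_1(Z)$ acts unipotently on every $\n_\ell$.
\end{lem}

Proof. Let $Z_m\to Z$ be the covers of (\ref{contr}.3). Choose the lift $F_m$ of
$F$ that fixes a given point $\eta_m$ over $\eta$. Then
$\bigcup_nF_m^{-n}(\eta_m)$ maps onto $[\eta]$, so it is dense in $Z_m$.

The space $H^0(Z_m^{\rm sm},\Omega^i)$ is finite dimensional, since $Z_m$ is
normal and projective. The map $F_m^*$ on it is $\tau$-linear and injective,
hence bijective. So a form that vanishes at $\eta_m$ vanishes on every
$F_m^{-n}(\eta_m)$, and is 0. Thus
$h^0(Z_m^{\rm sm},\Omega^i)\leq\binom{\dim Z}{i}$. The $Z_m$ are cofinal among
all covers, so Theorem~\ref{forms} and (\ref{arith}) apply. \qed

\medskip
Fix a cover $Z':=Z_m$ whose fundamental group $G'=N'\rtimes Q'$ acts unipotently
on every $\n_\ell$. Let $\beta:Z'\to X_{\mathbb K}$ be the natural finite map,
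$\eta'\in Z'$ the base point, and $H$ the pull-back of an ample divisor of $X$.

\begin{prop}\label{central}
$G'$ centralizes $\hat N$; in particular, $N$ is commutative. The group
$\Gamma:=\hat N/N'$ acts freely on $Z'$, and $\beta(\Gamma\eta')=[\eta]$. Its
closure $A\subset\Aut(Z')$ is a semiabelian variety, whose maximal torus meets
$\Gamma$ trivially.
\end{prop}

Proof. Let $\hat C=\prod\exp(\n_\ell^{G'})$ be the centralizer of $G'$ in
$\hat N$. By (\ref{contr}.2), the divisible group
$\Gamma_1:=\hat C/(\hat C\cap G')$ acts freely on $Z'$. Each
$\gamma\in\Gamma_1$ is $\mathbb K$-linear, and satisfies
$$
f^n\circ\beta\circ\gamma=f^n\circ\beta\quad\mbox{for some } n.
\eqno{(\ref{central}.1)}
$$
So $\gamma^*H\equiv H$ by (\ref{classes}). The automorphisms that preserve an
ample numerical class form a group of finite type. Thus the closure $A$ of
$\Gamma_1$ is an algebraic group. It is connected, since $\Gamma_1$ is divisible.

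The group $A$ acts on $B_1:=\Alb(Z')$ by translations, and the kernel of
$A\to B_1$ is affine \cite[Thm.2]{Bri10}. Every element of a connected, affine
group has a fixed point on $Z'$, by Borel's theorem. So $\Gamma_1$ meets every
connected, affine subgroup of $A$ trivially, and $\Gamma_1\to B_1$ has finite
kernel.

Lift the Albanese map to the universal covers. The group $\hat CG'$ then acts on
$\tilde B_1$ by translations. This gives a homomorphism
$$
\chi:\hat CG'\to\tilde B_1(\mathbb K)=\varprojlim_{[n]}B_1(\mathbb K),
$$
whose target is commutative and torsion free. If $\chi(c)=0$ for some
$1\neq c\in\exp(\n_\ell^{G'})$, then $\chi$ kills all roots of $c$. These give
infinitely many elements in the kernel of $\Gamma_1\to B_1$, which is impossible.

Therefore the differential of $\chi|_{N'}$ is a $G'$-invariant linear map on
$\n_\ell$ that is injective on $\n_\ell^{G'}$. Its kernel is a unipotent
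representation without invariants, hence 0. So $G'$ acts trivially on $\n_\ell$.
Thus $\hat C=\hat N$ is commutative, and $\Gamma_1=\Gamma$. The claim about the
orbit is (\ref{contr}.2--3).

Finally, $A$ is commutative, and $p^nA=A$ since $\Gamma$ is divisible. For large
$n$, multiplication by $p^n$ kills the unipotent part of $A$. So $A$ is a
quotient of a semiabelian variety. \qed

\begin{defn}
Let $B$ be an Abelian variety over a field $K$, and
$\Gamma\subset B(K^{\rm sep})$ a dense, divisible torsion subgroup. View its
$\ell$-primary part $\Gamma_\ell$ as an \'etale $\ell$-divisible subgroup of
$B[\ell^\infty]$. We say that $\Gamma$ is {\it cut out by endomorphisms} if each
$\Gamma_\ell$ is the image of some $e_\ell\in\End(B_{\bar K})\otimes\Z_\ell$.
\end{defn}

\begin{lem}\label{ideal}
Assume that $\Gamma$ is cut out by endomorphisms. Let $v$ be an element of a
right $\End(B_{\bar K})_\Q$-module $V$. If $ve_\ell=0$ in $V\otimes\Q_\ell$ for
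every $\ell$, then $v=0$.
\end{lem}

Proof. Write $e_\ell=\sum_ic_{\ell i}u_{\ell i}$, where the $u_{\ell i}$ are
endomorphisms and the $c_{\ell i}\in\Q_\ell$ are linearly independent over $\Q$.
Then $vu_{\ell i}=0$. The sum of the images of all the $u_{\ell i}$ contains
$\Gamma$, so it is $B$. By Poincar\'e reducibility, the $u_{\ell i}$ generate the
unit right ideal. \qed

\medskip
We use 2 theorems on an Abelian variety $B$ over a finitely generated field $K$.
The first is that $B(K)$ is finitely generated \cite{LN59}. The second is that
$$
\End(B)\otimes\Z_\ell=\End\bigl(B[\ell^\infty]\bigr).
$$
This is due to Tate, Zarhin and Mori for $\ell\neq p$ (see
\cite[Chap.XII]{MB85}), and to de~Jong for $\ell=p$ \cite[2.6]{dJ98}.

\begin{prop}\label{abelian}
$A$ is an Abelian variety, the orbit map $A\to Z'$ is an isomorphism, and
$\Gamma\subset A$ is cut out by endomorphisms.
\end{prop}

Proof. Let $\mathbb T\subset A$ be the maximal torus, and $B:=A/\mathbb T$. Since
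$A$ has a dense orbit, $B\to\Alb(Z')$ is an isogeny. Choose a finitely generated
field $K$ over which $f$, $Z'$, $\eta'$, $\beta$, $A$ and all endomorphisms of
$B$ are defined, and $\mathbb T$ splits.

For fixed $n$, the automorphisms satisfying (\ref{central}.1) form an \'etale
$K$-group of order $\leq d^n\deg(Z'/Z)$, since $f^n\circ\beta$ is generically
unramified. It contains at least $d^n$ elements of $\Gamma$. So $\Gamma$ has
finite index in the union of these groups, and is its largest divisible
subgroup. Thus each $\Gamma_\ell$ is an \'etale $\ell$-divisible group over $K$.
It embeds into both $A$ and $B$.

Let $V_\ell$ denote the rational Tate module formed from geometric points. By
\cite{KL81}, $\chi$ identifies the maximal Abelian pro-$\ell$ quotient of
$G'=N'\times Q'$, tensored with $\Q$, with $V_\ell B$. So $V_\ell B$ is the
direct sum of the spans of $\chi(N')$ and of $\chi(Q')$. The first summand is
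$V_\ell\Gamma$. The second is also Galois stable: $Q'$ is the kernel of the
action of $G'$ on the fiber of the tower $f^n$, and the tower is defined over
$K$. A multiple of the projection gives a surjection
$$
r_\ell:B[\ell^\infty]\to\Gamma_\ell\quad\mbox{over } K.
$$
Its composite with $\Gamma_\ell\subset B[\ell^\infty]$ is an element
$e_\ell\in\End(B)\otimes\Z_\ell$. Thus $\Gamma\subset B$ is cut out by
endomorphisms.

Consider the class $[A]$ in the finitely generated group
$\Ext^1_K(B,\mathbb T)\cong B^\vee(K)^{\dim\mathbb T}$. Choose $u\in\End(B)$
congruent to $e_\ell$ modulo $\ell^n$. Then $r_\ell$ lifts $u|_{B[\ell^n]}$ to
$A$. So $u^*[A]$ splits over $B[\ell^n]$, hence it is divisible by $\ell^n$.
Therefore $e_\ell^*[A]=0$, and $[A]$ is torsion by (\ref{ideal}).

So there is a surjection $A\to\mathbb T$ over $K$. It kills $\Gamma_p$, since
$\mathbb T$ has no points of order $p$. For $\ell\neq p$, it kills $\Gamma_\ell$
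since $r_\ell$ is surjective and
$\Hom_K(B[\ell^\infty],\mu_{\ell^\infty})=\varprojlim B^\vee(K)[\ell^n]=0$. As
$\Gamma$ is dense, $\mathbb T=1$.

The dense orbit of the Abelian variety $A$ is closed, so it is $Z'$. The action
is faithful and $A$ is commutative, so the stabilizer is trivial. \qed

\section{Specialization and the fibration}\label{fib.sec}

\begin{lem}\label{good}
Let $L$ be the quotient field of a Henselian DVR, $A$ an Abelian variety over
$L$, and $\Gamma\subset A(L)$ a subgroup that is cut out by endomorphisms. Then
$A$ has good reduction over a finite, separable extension of $L$, and $\Gamma$
specializes to a dense subgroup of the special fiber.
\end{lem}

Proof. We may assume that $A$ has semiabelian reduction, and that its
endomorphisms are defined over $L$. The quotient of $A[\ell^\infty]$ by its
finite part is $M\otimes\Q_\ell/\Z_\ell$, functorially in $A$. Here $M$ is the
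character group of the torus in the special fiber of $A^\vee$ \cite[IX]{SGA7}.

Being divisible, $\Gamma$ lies in the identity component of the N\'eron model.
So $\Gamma_\ell$ lies in the finite part, and $e_\ell$ kills $M\otimes\Q_\ell$.
Applying (\ref{ideal}) to $\Hom(M,\Q)$ gives that $M=0$. Thus $A$ extends to an
Abelian scheme $\mathcal A$, with special fiber $A_0$.

The map $A[\ell^\infty]\to\Gamma_\ell$ extends to $\mathcal A[\ell^\infty]$; for
$\ell=p$ this is \cite[1.2]{dJ98}. Let $v$ be the quotient map of $A_0$ by the
closure of $\Gamma$. Then $ve_\ell=0$ for every $\ell$, so $v=0$ by
(\ref{ideal}). \qed

\medskip
Identify $(Z',\eta')$ with $(A,0)$, and set $g:=\dim A$. The classes are
infinite, so $g>0$. Let $W\subset X\times X$ be the closure of $\bigcup_nR_n$.
Since the $R_n$ are \'etale over $X$, it is the closure of the image of $Z_\eta$.
In particular, it is irreducible.

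\begin{prop}\label{special}
For every $x\in X(k)$, the reduced fiber of $W$ over $x$ is $Z_x$. It is smooth
and irreducible, of dimension $g$.

Moreover, over a field extension of $k$, there are an Abelian variety $A_0$, a
homomorphism $\Gamma\to A_0$, and a finite surjection $\beta_0:A_0\to Z_x$. They
satisfy $\beta_0(0)=x$, $\beta_0(\Gamma)=[x]$ and (\ref{central}.1).
\end{prop}

Proof. Pick $(x,y)\in W(k)$. Choose a strictly Henselian DVR $\OO$, with quotient
field $L$, and a dominant map $\Spec\OO\to W$ that sends the closed point to
$(x,y)$. After a finite extension, $A$ and $\beta$ are defined over $L$, the
group $\Gamma$ is Galois stable, and our $L$-point of $W$ is
$(\beta(0),\beta(b))$ for some $b\in A(L)$.

The \'etale covers $R_n\to X$ split over $\OO$, so the points of
$\beta(\Gamma)=[\eta]$ are $L$-rational. Since $\beta$ is finite, the Galois
orbits in $\Gamma$ have bounded size. So $\Gamma\subset A(L)$ after a further
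finite extension. By (\ref{good}), we may assume that $A$ extends to an Abelian
scheme $\mathcal A$, and that $\Gamma$ is dense in its special fiber $A_0$.

The rational map $\beta:\mathcal A\dashrightarrow X$ is defined in codimension 1,
so its indeterminacy locus is a proper, closed subset of $A_0$. We claim that
this locus is $\Gamma$-invariant. If $\beta$ is defined at a point, then so is
$f^n\circ\beta\circ\gamma$, by (\ref{central}.1). Then so is $\beta\circ\gamma$,
since $f^n$ is finite and $\mathcal A$ is normal. As $\Gamma$ is dense in $A_0$,
the locus is empty.

We get a morphism $\beta_0:A_0\to X$. It is finite over the residue field, since
a line bundle on $\mathcal A$ that is ample on $A$ is also ample on $A_0$. The
sections $\beta(\gamma)$ give all sections of the $R_n$ over $\beta(0)$, so
$\beta_0(\Gamma)=[x]$. By density, $\beta_0(A_0)=Z_x$. Specializing $b$ shows
that $y\in Z_x$. The inclusion $\{x\}\times Z_x\subset W$ is clear.

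If $z$ were a singular point of $Z_x$, then the singular locus would contain
$Z_z$ by (\ref{classes}). This is impossible, since $\dim Z_z=g$. \qed

\begin{say}[Construction of $h$ and $\sigma$]
By (\ref{special}), 2 of the $Z_x$ are either equal or disjoint. Embed
$X\subset\PP^r$, and consider
$$
\bigl\{(x,H_0,\dots,H_g): Z_x\cap H_0\cap\dots\cap H_g\neq\emptyset\bigr\}
\subset X\times(\check\PP^r)^{g+1}.
$$
This is the image of a bundle over $W$, so it is closed and irreducible. Its
fiber over $x$ is supported on the Chow hypersurface of $Z_x$. Since $X$ is
smooth, it is a Cartier divisor, and it contains no fiber of the projection to
$X$. So it defines a morphism from $X$ to a complete linear system. The value at
$x$ is the unique multiple of the Chow hypersurface of $Z_x$ in that linear
system. Thus the reduced fibers of this morphism are exactly the $Z_x$. Let
$h:X\to T$ be its Stein factorization.

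Since $f^{-1}(Z_{f(x)})=Z_x$, there is a bijective morphism $\sigma:T\to T$ with
$h\circ f=\sigma\circ h$. For $u\in k(T)$, the 2 pull-backs of $u$ to $R_1$
agree, so $u=f^*u'$ for some $u'\in k(X)$. The function $u'$ is constant on
general fibers of $h$, and $k(T)$ is algebraically closed in $k(X)$, so
$u'\in k(T)$. Thus $\sigma$ is birational, hence an automorphism. This proves
(\ref{main}.1).
\end{say}

\begin{say}[Proof of (\ref{main}.2--3)]\label{fibers}
Choose $m$ such that the image of $G_m$ in $\prod\mathrm{GL}(\n_\ell)$ is torsion
free. By (\ref{contr}.3), the closures of the classes of $X_m$ are the connected
components of the preimages of the $Z_x$. Since $X_m\to X$ is Galois, so is the
extension of the function fields of the 2 bases. Thus (\ref{main}.2) for $X_m$
implies (\ref{main}.2) for $X$. We replace $X$ by $X_m$ for the rest of the
paper. Since $N$ is commutative, the monodromy action of $G$ on
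$[x]\cong\hat N/N$ is by conjugation, and it now has torsion free image.

The pull-back of $R_n\to X$ by $\beta_0$ is a trivial cover, with sections
$\beta_0\circ\gamma$. So the monodromy of $\pi_1(Z_x)$ on $[x]$ is finite, hence
trivial. Thus $R_n$ restricts over $Z_x$ to a disjoint union of graphs of
\'etale maps $s:Z_x\to Z_x$. These preserve the numerical class of an ample
divisor by (\ref{classes}), so they are automorphisms. They commute, since each
satisfies $s\circ\beta_0=\beta_0\circ\gamma$ for some $\gamma\in\Gamma$.

The closure of the group of all such $s$ is a commutative algebraic group, all
of whose orbits are dense. So it acts simply transitively, and $Z_x$ is an
Abelian variety. The formation of $W$ commutes with extensions of $k$, so the
same holds for all reduced geometric fibers of $h$.

It remains to show that the generic fiber is smooth. Set $K:=k(T)$, and let $Y$
be the generic fiber of $h$ over $K^{\rm sep}$. It is regular, and
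$H^0(Y,\OO_Y)=K^{\rm sep}$. By the topological invariance of \'etale covers, the
$R_n$ split over $Y$. So the maps $s$ are automorphisms of $Y$, and their closure
$\mathbb A$ is a smooth group of finite type over $K^{\rm sep}$. It acts
transitively on the geometric points.

The stack $[Y/\mathbb A]$ is reduced and has 1 point. So it is a gerbe over a
field, and smooth over that field \cite[Tags 06RC and 0DN8]{Stacks}. The field is
contained in $H^0(Y,\OO_Y)$, so it equals $K^{\rm sep}$. Hence $Y$ is smooth.
\qed
\end{say}

For the last step we use a regularity criterion of Koll\'ar \cite[Sec.4]{Kol25}.
Let $S$ be a normal scheme, and let a smooth group scheme over $S$, with
irreducible fibers, act rationally on a normal, projective $S$-scheme. Assume
that every \'etale local section acts as an isomorphism in codimension 1. Then
the action is regular.

\begin{say}[Proof of (\ref{main}.4)]
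By (\ref{fibers}), the generic fiber of $h$ is a torsor under an Abelian variety
$A_K$. Since the monodromy on $Z$ is trivial, we can take $Z'=Z$ in
Section~\ref{gen.sec}. So $\Gamma\subset A_K(K^{\rm sep})$ is cut out by
endomorphisms. The Galois group of $k(X)$ surjects onto that of $K$, so the
latter acts on $\Gamma$ through a torsion free group.

Let $t\in T$ be a point of codimension 1. Over a finite extension of the strict
Henselization of $\OO_{T,t}$, the morphism $h$ has a section, and the $R_n$ split
along it. So $\Gamma$ becomes rational there. Thus the inertia group at $t$ acts
on $\Gamma$ through a finite group, hence trivially.

By (\ref{good}), $A_K$ has potentially good reduction at $t$. The inertia group
acts on the special fiber by automorphisms, and it fixes the dense subgroup given
by $\Gamma$. So it acts trivially on the special fiber, hence on the torsion
points of $A_K$ of order prime to $p$. By the N\'eron--Ogg--Shafarevich criterion
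\cite[IX]{SGA7}, $A_K$ extends to an Abelian scheme $\mathcal A$ over
$\OO_{T,t}$.

An \'etale local section of $\mathcal A$ acts birationally on the corresponding
base change of $X$, which is regular. It is an isomorphism on the generic fiber.
The special fiber is geometrically irreducible and contains no rational curves,
while a divisor contracted by a birational map to a regular scheme is ruled
\cite{Abh56}. So the section acts as an isomorphism in codimension 1. By
Koll\'ar's criterion, $\mathcal A$ acts regularly.

The Abelian scheme and its action thus extend over every codimension 1 point of
$T$, hence over an open set $T^\circ$ as required. Each orbit is closed and
contains a class, so it is a whole reduced fiber. \qed
\end{say}

\begin{thebibliography}{BMS19}

\bibitem[Abh56]{Abh56} S.~Abhyankar, \emph{On the valuations centered in a local
domain}, Amer. J. Math. \textbf{78} (1956).

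\bibitem[BMS19]{BMS19} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological
Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES
\textbf{129} (2019).

\bibitem[Bri10]{Bri10} M.~Brion, \emph{Some basic results on actions of nonaffine
algebraic groups}, Symmetry and spaces, Progr. Math. \textbf{278}, 2010.

\bibitem[CD12]{CD12} D.-C.~Cisinski and F.~D\'eglise, \emph{Mixed Weil
cohomologies}, Adv. Math. \textbf{230} (2012).

\bibitem[CMZ20]{CMZ20} P.~Cascini, S.~Meng and D.-Q.~Zhang, \emph{Polarized
endomorphisms of normal projective threefolds in arbitrary characteristic}, Math.
Ann. \textbf{378} (2020).

\bibitem[Cre86]{Cre86} R.~Crew, \emph{Specialization of crystalline cohomology},
Duke Math. J. \textbf{53} (1986).

\bibitem[Del74]{Del74} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math.
IH\'ES \textbf{43} (1974).

\bibitem[dJ96]{dJ96} A.~J.~de~Jong, \emph{Smoothness, semi-stability and
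alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[dJ98]{dJ98} A.~J.~de~Jong, \emph{Homomorphisms of Barsotti--Tate groups
and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem[Esn03]{Esn03} H.~Esnault, \emph{Varieties over a finite field with
trivial Chow group of 0-cycles have a rational point}, Invent. Math.
\textbf{151} (2003).

\bibitem[FN07]{FN07} Y.~Fujimoto and N.~Nakayama, \emph{Endomorphisms of smooth
projective 3-folds with nonnegative Kodaira dimension, II}, J. Math. Kyoto Univ.
\textbf{47} (2007).

\bibitem[Fuj02]{Fuj02} Y.~Fujimoto, \emph{Endomorphisms of smooth projective
3-folds with non-negative Kodaira dimension}, Publ. RIMS \textbf{38} (2002).

\bibitem[GW10]{GW10} H.~Gl\"ockner and G.~Willis, \emph{Classification of the
simple factors appearing in composition series of totally disconnected
contraction groups}, J. Reine Angew. Math. \textbf{643} (2010).

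\bibitem[KL81]{KL81} N.~Katz and S.~Lang, \emph{Finiteness theorems in geometric
classfield theory}, Enseign. Math. \textbf{27} (1981).

\bibitem[KM74]{KM74} N.~Katz and W.~Messing, \emph{Some consequences of the
Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23}
(1974).

\bibitem[Kol25]{Kol25} J.~Koll\'ar, \emph{N\'eron models, minimal models, and
birational group actions}, arXiv preprint, 2025.

\bibitem[LN59]{LN59} S.~Lang and A.~N\'eron, \emph{Rational points of abelian
varieties over function fields}, Amer. J. Math. \textbf{81} (1959).

\bibitem[MB85]{MB85} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es
ab\'eliennes}, Ast\'erisque \textbf{129} (1985).

\bibitem[Nak10]{Nak10} N.~Nakayama, \emph{Separable endomorphisms of surfaces in
positive characteristic}, Adv. Stud. Pure Math. \textbf{60} (2010).

\bibitem[Nyg81]{Nyg81} N.~Nygaard, \emph{Slopes of powers of Frobenius on
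crystalline cohomology}, Ann. Sci. \'Ec. Norm. Sup. \textbf{14} (1981).

\bibitem[NZ09]{NZ09} N.~Nakayama and D.-Q.~Zhang, \emph{Building blocks of \'etale
endomorphisms of complex projective manifolds}, Proc. Lond. Math. Soc.
\textbf{99} (2009).

\bibitem[Ogu84]{Ogu84} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology II},
Duke Math. J. \textbf{51} (1984).

\bibitem[QSW24]{QSW} L.~Qin, Y.~Su and B.~Wang, \emph{Self-covering, finiteness,
and fibering over a circle}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[Rei14]{Rei14} C.~Reid, \emph{Endomorphisms of profinite groups}, Groups
Geom. Dyn. \textbf{8} (2014).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. \textbf{224}, 1971.

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en
g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. \textbf{288}, 1972.

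\bibitem[Sta]{Stacks} \emph{The Stacks project}.

\bibitem[vL18]{vL18} W.~van Limbeek, \emph{Towers of regular self-covers and
linear endomorphisms of tori}, Geom. Topol. \textbf{22} (2018).

\bibitem[Wan84]{Wan84} J.~S.~P.~Wang, \emph{The Mautner phenomenon for $p$-adic
Lie groups}, Math. Z. \textbf{185} (1984).

\end{thebibliography}

\end{document}
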